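\documentclass[reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Shrinkers and ancient solutions to $\alpha$-GCF]{Shrinkers of bounded Morse index and ancient flows by powers of Gauss curvature in $\mathbb{R}^{n+1}$}
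\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10, 35J96; Secondary 35K55, 52A20}

\begin{document}

\begin{abstract}
We show that, for small $\alpha>0$, the flow by the power $\alpha$ of the Gauss curvature in $\mathbb{R}^{n+1}$ has exactly one shrinker, up to rotations, near each nondegenerate critical point of the isoperimetric problem for polytopes. We determine its kernel and its Morse index. Conversely, shrinkers of bounded Morse index accumulate only at critical polytopes as $\alpha\to0$. For every $\alpha<\frac1{n+2}$, we prove that each closed convex ancient flow emerges from a shrinker, and we classify the flows which emerge from a nondegenerate one.
\end{abstract}

\maketitle

\section{Introduction}

A family of smooth closed strictly convex hypersurfaces $\Sigma_t\subset\R^{n+1}$ is called an $\alpha$-Gauss curvature flow ($\alpha$-GCF), where $\alpha>0$, if its position vector satisfies
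\begin{equation}\label{eq:flow}
\frac{\partial\mathbf X}{\partial t}=K^\alpha\,\mathbf N .
\end{equation}
Here $K>0$ is the Gauss curvature and $\mathbf N$ is the inner unit normal. Every such flow contracts to a point in finite time \cite{Chow85}. It is \textbf{ancient} if it is defined for all sufficiently negative $t$, and $\Sigma$ is a \textbf{shrinker} if $(-(1+n\alpha)t)^{\frac1{1+n\alpha}}\Sigma$ solves \eqref{eq:flow}.

\bigskip

The behavior of the flow changes at the affine power $\alpha=\frac1{n+2}$. Above it, the sphere is the only shrinker by Brendle-Choi-Daskalopoulos \cite{BCD}; see \cite{CCD,CCN,CGCF} for non-round ancient flows in this range. At the affine power, closed ancient flows are ellipsoids by Loftin-Tsui \cite{LT}. Below it there are many shrinkers, and the picture is understood only for curves.

\begin{theorem}[Andrews \cite{And03}, Choi-Sun \cite{CS1,CS2}]\label{thm:plane}
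Let $n=1$ and $\alpha<\frac13$. Up to rotations, the shrinkers are the circle and one curve with $k$-fold symmetry for each integer $3\le k<\sqrt{1+1/\alpha}$. This curve tends to a regular $k$-gon as $\alpha\to0$, its Morse index is $2k-1$, and its Jacobi fields come from rotations. After rescaling, every closed convex ancient flow converges exponentially to a shrinker as $t\to-\infty$.
\end{theorem}

The classification of the shrinkers rests on the period function of an ODE, and the index is found by Sturm theory. Neither tool is available when $n\ge2$. In this case non-round shrinkers were constructed under symmetry assumptions by Andrews \cite{And00} and Andrews-Rajpal \cite{AR}, and by bifurcation from the sphere by Liu-Lu \cite{LL} and Gao-Wan \cite{GW}. Closest to our work, Du-Wang-Zhu \cite{DWZ} obtained symmetric shrinkers which converge to any given regular polytope as $\alpha\to0$. These are existence theorems. Away from the bifurcation points, we do not know of an earlier result giving the uniqueness, the kernel, or the Morse index of a non-round shrinker for $n\geq 2$. In this paper we obtain all three for small $\alpha$, in every dimension and without symmetry, and we apply them to ancient flows. From now on $n\ge2$.

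\bigskip

For a function $u$ on $(\Sn,g)$ we write $\rr[u]=\nabla^2u+ug$. If $u(\cdot,t)$ is the support function of $\Sigma_t$, then
\begin{equation}\label{eq:normalize}
\bar u(\xi,\tau)=(1+n\alpha)^{-\frac1{1+n\alpha}}e^\tau u(\xi,-e^{-(1+n\alpha)\tau})
\end{equation}
solves the normalized flow $\bar u_\tau=-(\det\rr[\bar u])^{-\alpha}+\bar u$. The support function $h$ of a shrinker is a stationary solution, namely
\begin{equation}\label{eq:shrinker}
\det\rr[h]=h^{-1/\alpha}.
\end{equation}
This is also the isotropic $L_p$ Minkowski problem with $p=1-\frac1\alpha$. The linearized operator
\[
\LL v=\alpha h\tr\big(\rr[h]^{-1}\rr[v]\big)+v
\]
is self-adjoint for $(v,w)_h=\int_{\Sn}vw\,h^{-1-1/\alpha}$. Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $-\LL$, with orthonormal eigenfunctions $\varphi_j$. The \textbf{Morse index} is the number of negative $\lambda_j$. We call the shrinker \textbf{nondegenerate} if $\ker\LL$ consists of the infinitesimal rotations $\ip{A\xi}{\nabla h}$, $A\in\mathfrak{so}(n+1)$.

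The role of the regular polygons is played by the following polytopes. For distinct unit vectors $\xi_1,\dots,\xi_M$ which do not lie in a closed hemisphere, let $\V(\xi_1,\dots,\xi_M)$ be the volume of
\begin{equation}\label{eq:P}
P=\{x\in\R^{n+1}:\ip x{\xi_i}\le1\text{ for }1\le i\le M\}.
\end{equation}
Since $|\partial P|=(n+1)|P|$, the volume is a constant multiple of the isoperimetric ratio $|\partial P|^{n+1}/|P|^n$. We call $P$ a \textbf{critical polytope} if it is a critical point of $\V$. This is Lindel\"of's classical condition \cite{Lin} that $\xi_i$ is the centroid of the $i$-th facet for each $i$. We denote by $\iota(P)$ the number of \emph{positive} eigenvalues of the Hessian $\V''$, and we call $P$ \textbf{nondegenerate} if $\ker\V''$ consists of infinitesimal rotations.

\begin{theorem}[cf. Proposition \ref{prop:compact} and Theorem \ref{thm:spectrum}]\label{thm:index}
Any sequence of shrinkers with $\alpha\to0$ has a subsequence converging to the boundary of a convex body $P$. Along this subsequence the following hold.
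\begin{enumerate}
\item If $P$ is not a critical polytope, then the Morse index tends to infinity.
\item Suppose that $P$ is a critical polytope with $M$ facets. Then $\lambda_1,\dots,\lambda_M\to-1$, the next $nM$ eigenvalues satisfy $\lambda_{M+j}=\alpha(\mu_j+o(1))$, and the remaining ones are bounded below by a positive constant. Here $\mu_1\le\dots\le\mu_{nM}$ are the eigenvalues of $-\V''$ with respect to the inertia form \eqref{eq:inertia} of the facets.
\end{enumerate}
\end{theorem}

Our main result turns this into a one-to-one correspondence.

\begin{theorem}\label{thm:unique}
Let $P$ be a nondegenerate critical polytope with $M$ facets. There are $\eta_0,\alpha_0>0$ such that for $0<\alpha<\alpha_0$ there is, up to rotations, exactly one shrinker $\Sigma_\alpha^P$ within Hausdorff distance $\eta_0$ of $\partial P$. It converges to $\partial P$ as $\alpha\to0$, it is nondegenerate, and
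\[
\text{Morse index of }\Sigma_\alpha^P=M+\iota(P).
\]
Moreover, let $I\in\mathbb N$ and suppose that all critical polytopes with $M+\iota(P)\le I$ are nondegenerate. Then there are finitely many of them up to rotations, and for small $\alpha$ the corresponding $\Sigma^P_\alpha$ are, up to rotations, all the shrinkers of Morse index at most $I$.
\end{theorem}

The regular $k$-gon has $M=k$ and $\iota=k-1$, so the formula agrees with the number $2k-1$ in Theorem \ref{thm:plane}. Some examples in higher dimensions are listed in Table \ref{table}. The prisms with $k\ge7$ are saddle points of $\V$.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{l|c|c|c}
\hline
$P$ & $M$ & $\iota(P)$ & Morse index of $\Sigma_\alpha^P$\\ \hline
regular simplex $\triangle\subset\R^{n+1}$ & $n+2$ & $\frac{n(n+3)}2$ & $\frac{(n+1)(n+4)}2$\\
cube in $\R^{n+1}$ & $2n+2$ & $\frac{3n(n+1)}2$ & $\frac{(n+1)(3n+4)}2$\\
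$k$-gonal prism in $\R^3$, $k=3,4,5$ & $k+2$ & $2k+1$ & $3k+3$\\
$k$-gonal prism in $\R^3$, $k\ge7$ & $k+2$ & $k+6$ & $2k+8$\\ \hline
\end{tabular}
\vspace{0.3cm}
\caption{Some nondegenerate critical polytopes (Proposition \ref{prop:examples}).}
\label{table}
\end{table}

The next theorem concerns ancient flows. It holds for all powers below the affine one.

\begin{theorem}[cf. Proposition \ref{prop:limit}]\label{thm:ancient}
Let $0<\alpha<\frac1{n+2}$.
\begin{enumerate}
\item For every ancient $\alpha$-GCF, $\bar u(\cdot,\tau)$ converges smoothly to the support function of a shrinker as $\tau\to-\infty$.
\item Let $\Sigma$ be a nondegenerate shrinker of Morse index $I$. There is a family of ancient solutions $\bar u_{\boldsymbol a}$ converging to $\Sigma$, where $\boldsymbol a=(a_{n+3},\dots,a_I)\in\R^{I-n-2}$, such that every ancient flow converging to $\Sigma$ is a space-time translate of exactly one member. We have $\bar u_{\boldsymbol 0}=h$ and, as $\tau\to-\infty$,
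\begin{equation}\label{eq:layer}
\bar u_{\boldsymbol a}-\bar u_{\boldsymbol b}=\sum_j(a_j-b_j)e^{-\lambda_j\tau}\varphi_j+o\Big(\sum_j|a_j-b_j|e^{-\lambda_j\tau}\Big).
\end{equation}
\end{enumerate}
\end{theorem}

Thus the flows emerging from $\Sigma_\alpha^P$ depend on exactly $M+\iota(P)-n-2$ parameters. Near the bottom of the entropy range we get a classification with no hypothesis of nondegeneracy. Andrews-Guan-Ni \cite{AGN} showed that the entropy
\[
\mathcal E_\alpha(\partial\Omega)=\sup_{z\in\Omega}\frac\alpha{\alpha-1}\log\fint_{\Sn}\big(h_\Omega-\ip z\xi\big)^{1-\frac1\alpha}-\frac1{n+1}\log\frac{|\Omega|}{|B|}
\]
is nonincreasing along the flow. Here $h_\Omega$ is the support function of $\Omega$ and $B$ is the unit ball.

\begin{corollary}\label{cor:entropy}
There are $\alpha_0,\varepsilon>0$ depending only on $n$ such that, for $0<\alpha<\alpha_0$, the rotations of $\Sigma_\alpha^\triangle$ are the only shrinkers with entropy less than $\mathcal E_\alpha(\Sigma_\alpha^\triangle)+\varepsilon$. Up to rigid motions and time translations, the ancient flows with $\lim_{t\to-\infty}\mathcal E_\alpha(\Sigma_t)<\mathcal E_\alpha(\Sigma_\alpha^\triangle)+\varepsilon$ are exactly the members of the $\frac{n(n+3)}2$-parameter family emerging from $\Sigma^\triangle_\alpha$.
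\end{corollary}

\begin{remark}
We do not classify the shrinkers whose index is unbounded as $\alpha\to0$. Also, degenerate critical polytopes exist, for instance the hexagonal prism. Theorem \ref{thm:index} applies to them but Theorem \ref{thm:unique} does not.
\end{remark}

The proofs go as follows. At distance of order $\alpha$ from a facet normal, \eqref{eq:shrinker} becomes $\det D^2\psi=e^{-\psi}$ in $\R^n$. This is the equation of toric K\"ahler-Einstein metrics and of moment measures \cite{WZ,CK}, and Lindel\"of's condition is its solvability condition. Its spectral gap comes from the Brascamp-Lieb inequality \cite{BL}; see Klartag \cite{Kla}. Each facet thereby contributes one negative eigenvalue and $n$ small ones. To find the signs of the small eigenvalues, we rotate the facets independently and show that they interact only through the faces of codimension two. Once all shrinkers near $P$ are known to be nondegenerate and of the same index, a degree computation counts them. A similar eigenvalue pattern occurs for multi-bubble solutions of semilinear equations \cite{GGOS}. Counting by index and degree is a familiar device; Feng-Hu-Shan \cite{FHS} use it for the even $L_p$ Minkowski problem with finitely supported data.

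The paper has four more sections. Section \ref{sec:limit} describes the shape of shrinkers for small $\alpha$, and Section \ref{sec:spectrum} computes their spectra. Theorem \ref{thm:unique} is proved in Section \ref{sec:construction}, and ancient flows are treated in Section \ref{sec:ancient}.

\section{Limit shapes of shrinkers}\label{sec:limit}

We write $q=1/\alpha$. Integrals without a domain are taken over $\Sn$. In Sections \ref{sec:limit}--\ref{sec:construction}, the constants $C,c>0$ are independent of $q$, and we omit the index when we work with a sequence of solutions. For a smooth strictly convex body with support function $h$ we put
\[
S=\det\rr[h],\qquad U=S\,\rr[h]^{-1},\qquad X=\nabla h+h\xi .
\]
Then $X(\xi)$ is the boundary point with outer normal $\xi$, $S\,d\xi$ is the surface area measure, $\int\xi S=0$, and $U$ is divergence free. We write $U:\Theta=\tr(U\Theta)$.

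The surface area measure $S_\Omega$ depends weakly continuously on the convex body $\Omega$, and it determines $\Omega$ continuously up to translations \cite{Sch}. We need a refinement. Let $P$ be a polytope with facets $F_i$ and outer normals $\xi_i$. Sums over pairs $i,j$ will run over the \emph{ridges} $R_{ij}=F_i\cap F_j$ of dimension $n-1$. Let $\gamma_{ij}:[0,\theta_{ij}]\to\Sn$ be the shortest unit speed arc from $\xi_i$ to $\xi_j$. These arcs meet only at their endpoints. If $h\to h_P$ uniformly, then for continuous functions $f(x,\xi)$ and continuous symmetric forms $\Theta(x,\xi)$ on $T_\xi\Sn$,
\begin{align}
\int f(X,\xi)\,S&\to\sum_i\int_{F_i}f(x,\xi_i)\,dx,\label{eq:weak1}\\
\int U:\Theta(X,\xi)&\to\sum_{i<j}\int_{R_{ij}}\int_0^{\theta_{ij}}\Theta(x,\gamma_{ij})(\gamma_{ij}',\gamma_{ij}')\,d\theta\,dx.\label{eq:weak2}
\end{align}
Indeed, in an oriented orthonormal frame $E_a$ of $T_\xi\Sn$ let $\omega=\ip{dx}{E_1}\wedge\dots\wedge\ip{dx}{E_n}$. The two sides are the integrals of $f\omega$ and of $\sum\Theta_{ab}\ip{d\xi}{E_a}\wedge(E_b\lrcorner\,\omega)$ over the normal cycles. Normal cycles of convergent convex bodies have bounded mass and converge weakly \cite{HS}.

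\bigskip

We start with the finite dimensional problem. Let $P$ be as in \eqref{eq:P}. For $p=(e_i,a_i)_{i\le M}\in(\Sn\times\R)^M$ near $p_0=(\xi_i,1)_{i\le M}$, let $P(p)=\bigcap_i\{\ip x{e_i}\le a_i\}$, with facets $F_i(p)$ and facet centroids $c_i(p)$. For $\zeta=(\zeta_i)\in\bigoplus_i\xi_i^\perp$ define
\[
\ell_i(x)=\ip{\zeta_i}x,\qquad A_ix=\ip{\xi_i}x\zeta_i-\ip{\zeta_i}x\xi_i,\qquad w_{ij}=\frac{\zeta_j-A_i\xi_j}{\sin\theta_{ij}},
\]
and the inertia form
\begin{equation}\label{eq:inertia}
\mathcal I(\zeta,\zeta)=\sum_i\int_{F_i}\ell_i^2 .
\end{equation}

\begin{lemma}\label{lem:hessian}
The functions $|F_i(p)|$ and $c_i(p)$ are $C^1$ near $p_0$, and $\V$ is $C^2$. The polytope $P$ is critical if and only if $c_i=\xi_i$ for all $i$. In that case, with $\dot c_i$ the derivative of $c_i$ in the direction $\zeta$,
\begin{align}
\V''(\zeta,\zeta')&=-\sum_i|F_i|\ip{\dot c_i-\zeta_i}{\zeta_i'},\label{eq:H1}\\
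\V''(\zeta,\zeta)&=\sum_{i\ne j}\int_{R_{ij}}\ell_i\ip{w_{ij}}x=\sum_i|F_i||\zeta_i|^2+\sum_{i<j}\int_{R_{ij}}\frac{2\ell_i\ell_j-(\ell_i^2+\ell_j^2)\cos\theta_{ij}}{\sin\theta_{ij}}.\label{eq:H2}
\end{align}
\end{lemma}

\begin{proof}
For $\xi_j\ne\pm\xi_i$ write $\xi_j=\cos\theta_{ij}\,\xi_i+\sin\theta_{ij}\,\nu_{ij}$ with $\nu_{ij}\perp\xi_i$. After a rigid motion depending smoothly on $p$, the facet $F_i(p)$ is cut out of $\xi_i^\perp$ by affine inequalities with smooth coefficients. At $p_0$ they read $\ip y{\nu_{ij}}\le\tan(\theta_{ij}/2)$, so their hyperplanes are distinct. Hence integrals of smooth functions over $F_i(p)$ are $C^1$, and they are differentiated by the usual boundary formula.

When the normals move with velocity $\zeta$, the facet $F_i$ has outward velocity $-\ell_i$. Thus $d\V(\zeta)=-\sum_i\int_{F_i}\ell_i=-\sum_i|F_i|\ip{c_i-\xi_i}{\zeta_i}$, which gives everything but \eqref{eq:H2}. Along the path $e_i=e^{tA_i}\xi_i$, $a_i=1$, we have $\frac d{dt}\V=-\sum_i\int_{e^{-tA_i}F_i(t)}\ell_i$. The polytope $e^{-tA_i}F_i(t)$ stays in a fixed hyperplane, and at $t=0$ its side $R_{ij}$ has outward velocity $-\ip{w_{ij}}x$. This is the first equality in \eqref{eq:H2}. On $R_{ij}$,
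\[
\ip{w_{ij}}x=\frac{\ell_j-\ell_i\cos\theta_{ij}}{\sin\theta_{ij}}+\ip{\zeta_i}{\nu_{ij}},
\]
and the divergence theorem on $F_i$ gives the second.
\end{proof}

\begin{proposition}\label{prop:examples}
The polytopes in Table \ref{table}, circumscribed about the unit sphere, are critical and nondegenerate, with the stated values of $\iota(P)$.
\end{proposition}

\begin{proof}
They are critical by symmetry. Rotations give $\frac{n(n+1)}2$ null directions.

\emph{Simplex.} If $A\ne0$ is symmetric and traceless, then $\sum_i\ip{A\xi_i}{\xi_i}=0$, so there is $y$ with $\ip{A\xi_i}{\xi_i}=\ip y{\xi_i}$ for all $i$. The simplices $(\mathrm{Id}-tA)\triangle+ty$ have $a_i=1+O(t^2)$, $\zeta_i=A\xi_i-\ip y{\xi_i}\xi_i$ and $\dot c_i=y-A\xi_i$. By \eqref{eq:H1} and $\sum\xi_i=0$,
\[
\V''(\zeta,\zeta)=|F_1|\sum_i\big(2|\zeta_i|^2+\ip y{\xi_i}^2\big)\ge|F_1|\sum_i|A\xi_i|^2>0 .
\]
These $\frac{n(n+3)}2$ directions and the rotations exhaust the dimension $n(n+2)$.

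\emph{Cube.} Let $\zeta=V_a\pm W_a$ on the facet $\{x_a=\pm1\}$. Then \eqref{eq:H2} gives
\[
2^{-n-1}\V''(\zeta,\zeta)=\sum_{a<b}(W_a^b+W_b^a)^2+\frac23\sum_a|V_a|^2+\frac13\Big|\sum_aV_a\Big|^2,
\]
which is nonnegative and vanishes only on rotations.

\emph{Prism.} Let $\theta=2\pi/k$ and $\rho=\tan(\pi/k)$. The side normals are $\xi_j=(\cos j\theta,\sin j\theta,0)$. Put $t_j=(-\sin j\theta,\cos j\theta,0)$ and $\zeta_j=a_jt_j+(0,0,b_j)$, and let $\zeta=w\pm w'$ on the top and the bottom. Then \eqref{eq:H2} equals
\begin{multline*}
\sum_j\Big(\frac{2\rho^2(a_j-a_{j+1})^2}{\sin\theta}+\frac{16\rho}3b_j^2-\frac{2(b_j-b_{j+1})^2}{3\sin\theta}+\frac{8\rho^3}3a_j\ip w{t_j}+8\rho\, b_j\ip{w'}{\xi_j}\Big)\\+2k\rho(|w|^2+|w'|^2).
\end{multline*}
Expand $a_j,b_j$ in Fourier modes $m\in\mathbb Z/k\mathbb Z$. The modes $m=\pm1$ are $a_j=\ip y{t_j}$, $b_j=\ip{y'}{\xi_j}$. Together with $w,w'$ they contribute
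\[
2k\rho\big(\rho^2|y|^2+\tfrac23\rho^2\ip yw+|w|^2+|y'+w'|^2\big),
\]
which is nonnegative with a two dimensional kernel, as $\rho^2\le3$. For the other modes, the coefficient of $a$ is a positive multiple of $\sin^2(m\pi/k)$, and that of $b$ is a positive multiple of $4\sin^2(\pi/k)-\sin^2(m\pi/k)$. So the kernel has dimension three unless $k=6$. There is no negative direction if $k\le5$, and there are $k-5$ of them if $k\ge7$.
\end{proof}

Now let $h$ be a shrinker, so that $S=h^{-q}$. We have $\LL=\alpha h^{q+1}J$, where
\[
Jv=U:\rr[v]+qSv/h .
\]
The form $Q(v,w)=-\int wJv$ has eigenvalues $q\lambda_j$ with respect to $(\cdot,\cdot)_h$. Whenever $v_0>0$ on the support of $v$, integration by parts gives
\begin{equation}\label{eq:ground}
\int v_0^2\,U\Big(\nabla\frac v{v_0},\nabla\frac v{v_0}\Big)=\int\frac{v^2}{v_0}U:\rr[v_0]-\int v\,U:\rr[v].
\end{equation}
Let $\D(v,v)$ denote the left side for $v_0=h$. Then
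\begin{equation}\label{eq:Q}
Q(v,v)=\D(v,v)-(n+q)\|v\|_h^2 .
\end{equation}
Moreover $U^{ab}\nabla_bX=SE_a$ and $U:\nabla^2X=\nabla S-nS\xi$. Hence, for any smooth $Y:\Sn\to\R^{n+1}$,
\begin{equation}\label{eq:JY}
J\ip YX=U:\ip{\rr[Y]}X+S\Big(2\sum_a\ip{\nabla_aY}{E_a}+(q-n)\ip Y\xi\Big),
\end{equation}
where $\rr$ acts on each component of $Y$. In particular $J\ip{A\xi}X=0$ for $A\in\mathfrak{so}(n+1)$.

\begin{proposition}\label{prop:compact}
A sequence of shrinkers with $q\to\infty$ subconverges to the boundary of a convex body $\Omega\supset B$. The measure $S_\Omega$ is supported in $\{h_\Omega=1\}$, and $\int\xi\otimes\xi\,dS_\Omega$ is a multiple of the identity. If $\Omega$ is a polytope, then it is a critical polytope. Otherwise the Morse index tends to infinity.
\end{proposition}

\begin{proof}
Let $A$ be traceless and $v=\ip{A\xi}X$. Then $\int vS=0$ by the divergence theorem, $Jh=(n+q)S$, and $Jv=(q-n-2)\ip{A\xi}\xi S$ by \eqref{eq:JY}. Since $\int hJv=\int vJh$, we recover the known fact (cf. \cite{CW,AR}) that $d\nu=hS\,d\xi$ is isotropic. That is, $\int\ip\xi e^2d\nu=\frac{|\nu|}{n+1}$ for all unit vectors $e$.

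Let $\rho=\min h$ and $R=\max h=h(e)$. Then $h$ is $R$-Lipschitz and $h\ge R\ip\xi e_+$. Integrating over a cap of radius $\rho/(qR)$ about a minimum point,
\begin{equation}\label{eq:mass}
c\big(\rho/(qR)\big)^n\rho^{1-q}\le|\nu|\le C\rho^{1-q}.
\end{equation}
Put $L=2(R/\rho)^{n/(q-1)}$. Then $\nu(\{h>L\rho\})\le Cq^n2^{-q}|\nu|$, so that for large $q$
\[
\frac{|\nu|}{2(n+1)}\le\int_{\{h\le L\rho\}}\ip\xi e^2d\nu\le L\rho\int|\ip\xi e|S=2L\rho\int\ip\xi e_+S\le\frac{2L\rho}R|\nu| .
\]
Thus $R/\rho\le C$. As $|\nu|$ is $n+1$ times the enclosed volume, it is comparable to $\rho^{n+1}$, and \eqref{eq:mass} gives $\rho\to1$. So a subsequence converges to some $\Omega\supset B$. Since $S=h^{-q}\to0$ locally uniformly in $\{h_\Omega>1\}$, the claims about $S_\Omega$ follow.

If $\Omega$ is not a polytope, then $\supp S_\Omega$ is infinite. So there are arbitrarily many smooth functions $f$ with disjoint supports and $\int f^2dS_\Omega>0$. For each of them $\D(hf,hf)\le C_f\int\tr U$, and $\int\tr U$ is bounded because it is a multiple of a quermassintegral. By \eqref{eq:Q}, $Q(hf,hf)\to-\infty$, and the index diverges.

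If $\Omega$ is a polytope, then it has the form \eqref{eq:P}. Apply the identity $\int\nabla f=n\int f\xi$ to $f=\chi S$, where $\chi$ is a cutoff function near $\xi_i$. This gives $\int\chi(X/h-\xi)S=O(1/q)$, and \eqref{eq:weak1} yields $c_i=\xi_i$.
\end{proof}

Until the proof of Theorem \ref{thm:unique}, we fix a critical polytope $P$ and a smooth partition of unity $\chi_1,\dots,\chi_M$ with $\chi_i=1$ on an open cap $D_i$ about $\xi_i$. Note that $h_P>1$ away from the $\xi_i$.

We need to show that the area of each facet concentrates in a single cap of radius comparable to $1/q$. For use in Section \ref{sec:construction}, we do this for the more general equation
\begin{equation}\label{eq:aux}
\det\rr[h]=\sum_im_i,\qquad m_i=\chi_i\exp\big(q(\ip{b_i}\xi-\sigma\log h-\Lambda)\big),
\end{equation}
where $b=(b_i)\in(\R^{n+1})^M$, $\sigma\in[0,1]$ and $\Lambda\in[0,\Lambda_0]$. Shrinkers correspond to $b=0$, $\sigma=1$, $\Lambda=0$. The constant $\Lambda_0$ is chosen so that $\sigma\log h+\Lambda_0-1$ is a support function whenever $h$ is a smooth support function with $|h-h_P|\le\frac12$. This is possible because $\nabla^2\log h\ge-Cg$. We set
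\[
z_i=\int\xi\,m_i,\qquad e_i=z_i/|z_i| .
\]

\begin{lemma}\label{lem:conc}
There are $\eta,q_0,C>0$ such that the following hold for every smooth strictly convex solution of \eqref{eq:aux} with $q\ge q_0$ and $|h-h_P|\le\eta$.
\begin{enumerate}
\item $|b|\le C$.
\item If $\sigma=1$, then $\int|\xi-e_i|\,m_i\le C/q$. Moreover, $b_i-\Lambda\xi_i\to0$ and $m_i\,d\xi\rightharpoonup|F_i|\delta_{\xi_i}$ when $h\to h_P$ and $q\to\infty$.
\item If $\Lambda=\Lambda_0$ and $z_i=|F_i|\xi_i$, then $\int|\xi-\xi_i|^2m_i\le Cq^{-1}\log q$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to prove the estimates along a subsequence of any sequence of solutions with $h\to h_P$ and $q\to\infty$. We may assume that $\sigma$ and $\Lambda$ converge.

(1) On $D_i$ we have $m_i\,d\xi=S\,d\xi\rightharpoonup|F_i|\delta_{\xi_i}$. So $m_i\ge1$ at some points tending to $\xi_i$, and the infimum of $m_i$ over any fixed open subset of $D_i$ is bounded. If $|b_i|\to\infty$ and $b_i/|b_i|\to\beta$, it follows that $\ip\beta{\xi_i}\ge0$ and that $\ip\beta\xi\le0$ on $D_i$. This forces $\beta=0$, which is absurd. Hence $b_i$ is bounded, and the same two facts give $\ip{b_i}{\xi_i}-\Lambda\to0$.

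(2) As in the previous proof, for fixed $\chi\in C_c^\infty(D_i)$ we have
\begin{equation}\label{eq:balance}
\int\chi\big(b_i-\ip{b_i}\xi\xi-X/h+\xi\big)S=O(1/q).
\end{equation}
Since $c_i=\xi_i$, we conclude that $b_i-\Lambda\xi_i\to0$. So $\ip{b_i}\xi-\log h-\Lambda$ tends uniformly to $-\Lambda(1-\ip{\xi_i}\xi)-\log h_P$, which is negative on $\supp\chi_i\setminus\{\xi_i\}$. Consequently, for every $\epsilon>0$, the exponential factor in $m_i$ is at most $e^{-c(\epsilon)q}$ on $\supp\chi_i\cap\{|\xi-\xi_i|\ge\epsilon\}$. In particular $m_i\,d\xi\rightharpoonup|F_i|\delta_{\xi_i}$ and $e_i\to\xi_i$.

Let $\mu$ be the probability measure proportional to $m_i\,d\xi$, let $\bar\xi=\int\xi\,d\mu$, and let $T_k=\int|\xi-e_i|^kd\mu$. Then $|e_i-\bar\xi|=T_2/2$ and, for fixed $\epsilon$,
\begin{equation}\label{eq:T2}
T_2\le2\epsilon T_1+o(1/q).
\end{equation}
Apply the divergence theorem to $m_iZ$, where $Z=e_i-\ip\xi{e_i}\xi=e_i-\xi+\frac12|\xi-e_i|^2\xi$. We get $\int\ip{b_i-X/h}Z\,d\mu=O(1/q)$. Since $\int Z\,d\mu=O(T_2)$ and $h=h(e_i)+O(|\xi-e_i|)$, it follows that
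\begin{equation}\label{eq:upper}
\int\ip X{\xi-\bar\xi}\,d\mu\le C/q+CT_2 .
\end{equation}

We claim that the left side controls $T_1$. The affine function $l_\xi(x)=h(\xi)-\ip x\xi$ is nonnegative on the body, and the left side of \eqref{eq:upper} equals $\iint l_\xi(X(\xi''))\,d\mu(\xi'')\,d\mu(\xi)$. By \eqref{eq:weak1}, the image of $\mu$ under $X$ converges to the uniform distribution on $F_i$. So $\int|\ip Xw-t|\,d\mu\ge c$ for all $t\in\R$ and all unit vectors $w$ with $|\ip w{\xi_i}|\le\frac12$. If $\xi,\xi'$ are within $\epsilon\le\frac12$ of $\xi_i$, then $|\ip{\xi-\xi'}{\xi_i}|\le\epsilon|\xi-\xi'|$, and hence
\[
c|\xi-\xi'|\le\int|l_\xi(X)-l_{\xi'}(X)|\,d\mu\le\int l_\xi(X)\,d\mu+\int l_{\xi'}(X)\,d\mu .
\]
We integrate in $\xi$ and $\xi'$ and use \eqref{eq:upper} to obtain
\[
T_1\le\iint|\xi-\xi'|\,d\mu\,d\mu+\tfrac12T_2\le C/q+CT_2+o(1/q),
\]
with $C$ independent of $\epsilon$. For small $\epsilon$, \eqref{eq:T2} now gives $T_1\le C/q$.

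(3) Let $f=\sigma\log h+\Lambda_0$. As $se^{-qs}\le1/q$ for all $s\in\R$, we have $\int fm_i\le\ip{b_i}{z_i}+C/q$. As $f-1$ is a support function, sublinearity gives $\int(f-1)m_i\ge|z_i|(f(\xi_i)-1)$. Finally, $\ip{b_i}\xi-f$ is uniformly Lipschitz and $\int m_i\le C$, so $\ip{b_i}{\xi_i}-f(\xi_i)\le Cq^{-1}\log q$. Altogether,
\[
\frac12\int|\xi-\xi_i|^2m_i=\int m_i-|z_i|\le Cq^{-1}\log q .\qedhere
\]
\end{proof}

For a shrinker near $P$ we put $\phi=q\log h+n\log q$, so that $S=q^ne^{-\phi}$, and we let $d$ be the distance to $\{e_1,\dots,e_M\}$ in $\Sn$. Extend $h$ to $\R^{n+1}$ with homogeneity one, and define
\[
\hat\psi_i(y)=q\big(h(e_i+y/q)-h(e_i)\big)+\phi(e_i),\qquad \xi(y)=\frac{e_i+y/q}{|e_i+y/q|},\qquad y\in e_i^\perp .
\]
We identify $e_i^\perp$ with $\xi_i^\perp\cong\R^n$ by the smallest rotation taking $e_i$ to $\xi_i$.

\begin{lemma}\label{lem:bubble}
For a sequence of shrinkers with $h\to h_P$ and $q\to\infty$, we have
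\begin{equation}\label{eq:growth}
cqd-C\le\phi\le Cqd+C\quad\text{on }\Sn .
\end{equation}
Along a subsequence, $\hat\psi_i$ converges in $C^2_{\rm loc}(\R^n)$ to a smooth convex function $\psi_i$ with $\det D^2\psi_i=e^{-\psi_i}\in L^1(\R^n)$, and $\phi(\xi(y))\to\psi_i(y)$ locally uniformly.
\end{lemma}

\begin{proof}
The function $\phi$ is $Cq$-Lipschitz. By Lemma \ref{lem:conc}(2), the integral of $q^ne^{-\phi}$ over a cap of radius $C/q$ about $e_i$ lies between two positive constants. Hence $\phi(e_i)$ is bounded, which gives the upper bound in \eqref{eq:growth}. The functions $\hat\psi_i$ are convex and uniformly Lipschitz, $\phi(\xi(y))-\hat\psi_i(y)\to0$ locally uniformly, and
\[
\det D^2\hat\psi_i=(1+|y|^2/q^2)^{-\frac{n+2}2}e^{-\phi(\xi(y))}.
\]
So any limit $\psi_i$ is an Alexandrov solution of $\det D^2\psi_i=e^{-\psi_i}$ with $\int_{\R^n}e^{-\psi_i}<\infty$. In particular $\psi_i\to\infty$ at infinity, and its graph contains no line. By Caffarelli's localization theorem \cite{Caf1} it is strictly convex. His interior $C^{2,\gamma}$ estimate \cite{Caf2} then gives the smoothness and the convergence.

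Since every limit is coercive, convexity gives $\hat\psi_i\ge c|y|-C$ on all of $\R^n$. As $h(\xi(y))=h(e_i+y/q)(1+|y|^2/q^2)^{-1/2}$, the lower bound in \eqref{eq:growth} follows on small caps of fixed radius about the $e_i$. Outside these caps $h\ge1+c$.
\end{proof}

\section{Spectra of shrinkers near a polytope}\label{sec:spectrum}

In this section we consider a sequence of shrinkers with $h\to h_P$ and $q\to\infty$, and we prove the following.

\begin{theorem}\label{thm:spectrum}
Let $\mu_1\le\dots\le\mu_{nM}$ be the eigenvalues of $-\V''$ with respect to $\mathcal I$. Then
\[
\lambda_j\to-1\quad(j\le M),\qquad q\lambda_{M+j}\to\mu_j\quad(j\le nM),\qquad\liminf\lambda_{(n+1)M+1}>0 .
\]
If $P$ is nondegenerate, then for large $q$ the shrinker is nondegenerate and has Morse index $M+\iota(P)$.
\end{theorem}

The natural norm is $\|v\|_*^2=\D(v,v)+q\|v\|_h^2$. Away from the points $e_i$ the operator $J$ is very degenerate, and we have no pointwise control of the individual principal radii. The next Hardy inequality takes its place.

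\begin{lemma}\label{lem:hardy}
For $v\in H^1(\Sn)$, $s\ge1/q$ and $R\ge1$,
\begin{align}
\int_{\{d\le s\}}v^2\tr U&\le Cs^2\|v\|_*^2,\label{eq:hardy}\\
\int_{\{qd\ge R\}}v^2S&\le Ce^{-cR}q^{-1}\|v\|_*^2.\label{eq:tail}
\end{align}
\end{lemma}

\begin{proof}
Let $\Phi=1+q(1/\min h-1/h)$. By \eqref{eq:growth}, $\Phi$ is comparable to $1+qd$. From $\dv(h^2U\nabla f)=h(U:\rr[hf]-nSf)$ we get
\[
-\dv(h^2U\nabla\Phi)=qh\tr U-nqS .
\]
We multiply by $(v/h)^2/\Phi$, integrate by parts, and use Young's inequality. This gives
\begin{equation}\label{eq:hardy0}
\int v^2\Big(\frac{q\tr U}{h\Phi}+\frac{U(\nabla\Phi,\nabla\Phi)}{2\Phi^2}\Big)\le2\D(v,v)+nq\int\frac{v^2S}{h^2}\le C\|v\|_*^2 .
\end{equation}
As $\Phi\le Cq$, this proves \eqref{eq:hardy} for $s\ge c$.

For small $s$, multiply $v$ by a cutoff function of $\Phi/(qs)$. We obtain $\tilde v$ which equals $v$ on $\{d\le s\}$ and is supported in the disjoint caps of radius $s'=Cs\le\frac12$ about the $e_i$. By \eqref{eq:hardy0}, $\D(\tilde v,\tilde v)\le C\|v\|_*^2$. On the $i$-th cap take $v_0=\ip\xi{e_i}-\cos2s'$. Then $0<v_0\le2s'^2$ and $\rr[v_0]=-(\cos2s')g$. So \eqref{eq:ground} gives
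\[
\frac1{4s'^2}\int\tilde v^2\tr U\le-\int\tilde v\,U:\rr[\tilde v]=\D(\tilde v,\tilde v)-n\|\tilde v\|_h^2\le C\|v\|_*^2,
\]
which proves \eqref{eq:hardy}.

By the arithmetic-geometric mean inequality, $\tr U\ge nS^{1-1/n}=nq^{-1}e^{\phi/n}S$. Thus \eqref{eq:growth} and \eqref{eq:hardy} give $\int_{\{R\le qd\le2R\}}v^2S\le CR^2e^{-cR}q^{-1}\|v\|_*^2$. Summing over dyadic annuli, we obtain \eqref{eq:tail}.
\end{proof}

Next we construct the approximate kernel. Near each $e_i$ we use an exact Jacobi field, so that no rate of convergence is needed in Lemma \ref{lem:bubble}.

\begin{lemma}\label{lem:kernel}
There are smooth functions $v_\zeta$, depending linearly on $\zeta\in\bigoplus_i\xi_i^\perp$, such that $|v_\zeta|\le C|\zeta|$, $v_\zeta=\ip{A_i\xi}X$ on the cap of radius $q^{-1/2}$ about $e_i$, and
\begin{align}
Q(v_\zeta,v_\zeta)&=-\V''(\zeta,\zeta)+o(1)|\zeta|^2,\label{eq:Qzz}\\
|Q(v_\zeta,w)|&\le o(1)|\zeta|\,\|w\|_*\qquad\text{for all }w\in H^1(\Sn).\label{eq:Qzw}
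\end{align}
\end{lemma}

\begin{proof}
Let $|\zeta|=1$ and fix a small $\delta>0$. Let $\kappa$ be a smooth function with $\kappa=0$ on $[0,1]$ and $\kappa=1$ on $[2,\infty)$. On the half of $\gamma_{ij}$ starting at $\xi_i$, define
\[
Y(\gamma_{ij}(\theta))=A_i\gamma_{ij}(\theta)+\kappa(\theta/\delta)\sin\theta\;w_{ij}.
\]
For $\theta\ge2\delta$ this is the linear map of $\mathrm{span}\{\xi_i,\xi_j\}$ which sends $\xi_i,\xi_j$ to $\zeta_i,\zeta_j$. So the two halves of the arc fit together. Extend $Y$ smoothly to $\Sn$, linearly in $\zeta$, so that $|Y|\le C$ and $Y=A_i\xi$ on the cap of radius $\delta/2$ about $\xi_i$. Let $G_\delta$ be the complement of these open caps. On each half arc, $\rr[Y](\gamma_{ij}',\gamma_{ij}')=Y''+Y$ is supported in $[\delta,2\delta]$, and there
\begin{equation}\label{eq:Yarc}
Y=\zeta_i+O(\delta),\qquad|Y''+Y|\le C/\delta,\qquad\int_\delta^{2\delta}(Y''+Y)\,d\theta=w_{ij}+O(\delta).
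\end{equation}

Put $v=\ip YX$ and $\Theta=\ip{\rr[Y]}X$. Both $Jv$ and $\Theta$ vanish outside $G_\delta$. On $G_\delta$ the function $S$ is exponentially small and $|Jv-U:\Theta|\le C_\delta qS$ by \eqref{eq:JY}. Hence, for fixed $\delta$,
\[
Q(v,w)=-\int w\,U:\Theta+o(1)\|w\|_h .
\]
We take $w=v$ and use \eqref{eq:weak2}, \eqref{eq:Yarc} and \eqref{eq:H2}. This gives
\[
\lim_{q\to\infty}Q(v,v)=-\sum_{i\ne j}\int_{R_{ij}}\ell_i\ip{w_{ij}}x+O(\delta)=-\V''(\zeta,\zeta)+O(\delta).
\]

For general $w$, choose a continuous tangent field $\mathbf t$ on $\Sn$ with $|\mathbf t|\le1$ which is a unit tangent to the arcs in $G_\delta$. Since $U>0$, we have
\[
\int_{G_\delta}\Big|\frac U{\tr U}-\mathbf t\otimes\mathbf t\Big|^2\tr U\le2\int_{G_\delta}\big(\tr U-U(\mathbf t,\mathbf t)\big)\to0
\]
by \eqref{eq:weak2}. Together with \eqref{eq:hardy} for $s=\pi$, this shows
\[
|Q(v,w)|\le\int|w|\,|\Theta(\mathbf t,\mathbf t)|\tr U+o(1)\|w\|_* .
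\]
By \eqref{eq:weak2} and \eqref{eq:Yarc}, the integral of $\Theta(\mathbf t,\mathbf t)^2\tr U$ over $\{d\le3\delta\}$ is at most $C/\delta+o(1)$, and its integral over $\{d>3\delta\}$ tends to zero. The Cauchy-Schwarz inequality and \eqref{eq:hardy} with $s=3\delta$ and $s=\pi$ give
\[
|Q(v,w)|\le\big(C\sqrt\delta+o(1)\big)\|w\|_* .
\]
The lemma follows by letting $\delta\to0$ sufficiently slowly along the sequence.
\end{proof}

\begin{lemma}\label{lem:coercive}
If $q$ is large and $w$ is orthogonal with respect to $(\cdot,\cdot)_h$ to all $h\chi_i$ and all $v_\zeta$, then $Q(w,w)\ge c\|w\|_*^2$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{eq:Q}, along a subsequence there are such $w$ with $\|w\|_h=1$ and $\D(w,w)\le q(1+o(1))$. Consider the function $(w/h)(\xi(y))$ near $e_i$. By Lemma \ref{lem:bubble}, on compact sets of $y$ the measure $hS\,d\xi$ converges to $d\nu_i=e^{-\psi_i}dy$, and the coefficients of $q^{-1}\D$ converge uniformly to those of
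\[
\D_i(f)=\int_{\R^n}(D^2\psi_i)^{-1}(Df,Df)\,d\nu_i .
\]
So these functions subconverge, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, to functions $f_i$ with $\sum_i\D_i(f_i)\le1$. No mass is lost, by \eqref{eq:tail}. Since $v_\zeta$ is bounded and $v_\zeta(\xi(y))\to\ip{\zeta_i}{D\psi_i(y)}$, we get
\begin{equation}\label{eq:orth}
\sum_i\int_{\R^n}f_i^2\,d\nu_i=1,\qquad\int_{\R^n}f_i\,d\nu_i=0,\qquad\int_{\R^n}f_i\,D\psi_i\,d\nu_i=0 .
\end{equation}

We now use the Brascamp-Lieb inequality with its equality case, and we recall the $L^2$ proof. Let $L_i=\Delta-\ip{D\psi_i}{D}$. By \cite{CFM}, $L_i(C_c^\infty)$ is dense among the functions of mean zero in $L^2(\nu_i)$, so we can choose $u_k\in C_c^\infty$ with $-L_iu_k\to f_i$. Bochner's formula $\int (L_iu)^2d\nu_i=\int(|D^2u|^2+D^2\psi_i(Du,Du))\,d\nu_i$ gives, with $Z_i=(D^2\psi_i)^{-1}Df_i$,
\[
\D_i(f_i)-\int_{\R^n}f_i^2\,d\nu_i=\int_{\R^n}\Big(D^2\psi_i(Z_i-Du_k,Z_i-Du_k)+|D^2u_k|^2-(f_i+L_iu_k)^2\Big)d\nu_i .
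\]
Letting $k\to\infty$, the left side is nonnegative. Its sum over $i$ is nonpositive, so it vanishes. Then $Du_k\to Z_i$ and $D^2u_k\to0$ in $L^2_{\rm loc}$, and hence $Z_i$ is constant. Thus $f_i-\ip{Z_i}{D\psi_i}$ is constant for each $i$, which contradicts \eqref{eq:orth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectrum}]
By \eqref{eq:weak1}, Lemma \ref{lem:conc}(2) and $c_i=\xi_i$,
\[
(h\chi_i,h\chi_j)_h\to|F_i|\delta_{ij},\qquad(h\chi_i,v_\zeta)_h\to0,\qquad\|v_\zeta\|_h^2\to\mathcal I(\zeta,\zeta).
\]
So each $v\in H^1(\Sn)$ has a unique decomposition $v=\sum_it_ih\chi_i+v_\zeta+w$ with $w$ as in Lemma \ref{lem:coercive}. We have $\D(h\chi_i,h\chi_i)\le C$. Hence $\|h\chi_i\|_*\le C\sqrt q$ and $|Q(h\chi_i,w)|=|\D(h\chi_i,w)|\le C\|w\|_*$. For fixed $\mu\in\R$, Lemma \ref{lem:kernel} therefore gives
\begin{multline*}
Q(v,v)-\mu\|v\|_h^2=-q\sum_i|F_i|t_i^2-(\V''+\mu\mathcal I)(\zeta,\zeta)+Q(w,w)\\+o(1)\big(q|t|^2+|\zeta|^2+\|w\|_*^2\big).
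\end{multline*}
If $\mu$ is none of the $\mu_j$, then by Lemma \ref{lem:coercive} this form has, for large $q$, no kernel and index $M+\#\{j:\mu_j<\mu\}$. This proves $q\lambda_{M+j}\to\mu_j$. Lemma \ref{lem:coercive} also gives $\lambda_{(n+1)M+1}\ge c$. The positive function $h$ is an eigenfunction, so $\lambda_1=-1-n\alpha$, and testing with the $h\chi_i$ gives $\lambda_M\le-1+o(1)$.

If $P$ is nondegenerate, then $\iota(P)$ of the $\mu_j$ are negative and exactly $\frac{n(n+1)}2$ vanish. The functions $\ip{A\xi}X$, $A\in\mathfrak{so}(n+1)$, lie in $\ker\LL$. They form a space of dimension $\frac{n(n+1)}2$, since their squared norms converge to $\sum_i\int_{F_i}\ip{A\xi_i}x^2$. So they account for all the eigenvalues with $\mu_j=0$.
\end{proof}

Proposition \ref{prop:compact} and Theorem \ref{thm:spectrum} together prove Theorem \ref{thm:index}.

\section{Construction and uniqueness of shrinkers}\label{sec:construction}

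In this section $P$ is nondegenerate. We count the shrinkers near $P$ by the Leray-Schauder degree, deforming \eqref{eq:shrinker} through \eqref{eq:aux} to the classical Minkowski problem.

By Chou-Wang \cite{CW}, for each positive $f\in C^{1/2}(\Sn)$ the equation $\det\rr[k]=fk^{n+1}$ has a unique positive convex solution $k=\mathcal S(f)\in C^{2,1/2}$. The linearized equation at $k$ is given by the operator
\[
Nv=-U:\rr[v]+(n+1)Sv/k,
\]
which is positive definite by \eqref{eq:ground}. So $\mathcal S$ is $C^1$. The maximum principle bounds $k$ in terms of $\min f$, and bounded support functions are uniformly Lipschitz. It follows that
\[
\F_{\sigma,\Lambda}(h,b)=h-\mathcal S\Big(h^{-n-1}\sum_im_i\Big)
\]
differs from $h$ by a compact map on the closure of
\[
\OO=\big\{(h,b)\in C^{1/2}(\Sn)\times(\R^{n+1})^M:\|h-h_P\|_{C^{1/2}}<\eta,\ |b|<L\big\}.
\]
The zeros of $\F_{\sigma,\Lambda}$ are the smooth strictly convex solutions of \eqref{eq:aux}. We fix $L$ larger than $\sqrt M\Lambda_0$ and than the constant in Lemma \ref{lem:conc}(1). Below, $\eta$ is first chosen small, and then $q$ is large.

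We complete $\F_{\sigma,\Lambda}=0$ by two different sets of $(n+1)M$ equations. Let $\pi$ be the orthogonal projection of $(\R^{n+1})^M$ onto $E=\{(A\xi_i)_i:A\in\mathfrak{so}(n+1)\}$, and put
\[
\bar e_i(h)=\frac{\int\xi\chi_ih^{-q}}{\int\chi_ih^{-q}},\qquad G(h)=\pi(\bar e_1,\dots,\bar e_M).
\]
The condition $G=0$ will fix the rotation. Define
\[
\Psi_1(h,b)=b+G(h),\qquad\Psi_2(h,b)=\Big(z_i-|F_i|\xi_i+\int(h-h_P)\xi\Big)_{i\le M}.
\]

\begin{lemma}\label{lem:local}
The zeros of $(\F_{1,0},\Psi_1)$ in $\OO$ are the pairs $(h,0)\in\OO$ where $h$ is a shrinker with $G(h)=0$. Each of them is isolated and has local degree $(-1)^{M+\iota(P)}$.
\end{lemma}

\begin{proof}
In this proof, limits are taken as $\eta\to0$ and $q\to\infty$. At a zero, $b_i=A\xi_i$ for some $A\in\mathfrak{so}(n+1)$, and $b\to0$ by Lemma \ref{lem:conc}(2). We have $S=Wh^{-q}$ with $W=1+\sum_i\chi_i(e^{q\ip{b_i}\xi}-1)$. The field $A\xi$ is divergence free, and $\int\ip{A\xi}{\nabla h}S=0$ since volume is invariant under rotations. As $h\ge1+c$ on $\supp\nabla\chi_i$,
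\[
0=\frac1q\int h^{1-q}\ip{A\xi}{\nabla W}=\sum_i\int\ip{A\xi}{b_i}hm_i+O(e^{-cq})|b|^2=\sum_i|F_i||b_i|^2+o(1)|b|^2 .
\]
Hence $b=0$, and $h$ is a shrinker. By Theorem \ref{thm:spectrum}, its index is $M+\iota(P)$ and $\ker J$ consists of the functions $k_A=\ip{A\xi}{\nabla h}$.

Let $T\beta=qS\sum_i\chi_i\ip{\beta_i}\xi$. The derivative of $(\F_{1,0},\Psi_1)$ at $(h,0)$ is
\[
(v,\beta)\mapsto\big(N^{-1}(-Jv+T\beta),\ \beta+G'v\big).
\]
Eliminating $\beta$, we must show that $\mathcal A_s=-N^{-1}(J+sTG')$ is invertible and of degree $(-1)^{M+\iota(P)}$ for $s=1$. For $A,A'\in\mathfrak{so}(n+1)$, integration by parts gives
\[
G'k_A\to-(A\xi_i)_i,\qquad\int k_{A'}T\beta=\frac q{q-1}\sum_i\int h^{1-q}\ip{A'\xi}{\nabla(\chi_i\ip{\beta_i}\xi)}\to\sum_i|F_i|\ip{A'\xi_i}{\beta_i}.
\]
Suppose that $\mathcal A_sv=0$ with $0<s\le1$. Pairing $Jv+sTG'v=0$ with all $k_{A'}$ shows that $G'v\in E$ vanishes. Then $v\in\ker J$, and so $v=0$. Thus it suffices to find the degree for small $s$. The operator $\mathcal A_0$ is self-adjoint for the inner product $\int wNv$, and it has $M+\iota(P)$ negative eigenvalues. To first order in $s$, its zero eigenvalues are perturbed by the form
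\[
-\int k_{A'}TG'k_A\to\sum_i|F_i|\ip{A'\xi_i}{A\xi_i}.
\]
The limit is positive definite, so they move into the right half plane. This gives the stated degree.
\end{proof}

\begin{lemma}\label{lem:exchange}
The maps $(\F_{1,0},\Psi_1)$ and $(\F_{1,0},\Psi_2)$ have no zero on $\partial\OO$, and their degrees on $\OO$ agree up to sign. At their zeros, $h\to h_P$ as $q\to\infty$.
\end{lemma}

\begin{proof}
For $p=(e_i,a_i)_i$ near $p_0$, consider the finite dimensional maps
\begin{align*}
\hat\Psi_1(p)&=\big(c_i(p)/a_i+(\log a_i-1)e_i\big)_i+\pi(e_1,\dots,e_M),\\
\hat\Psi_2(p)&=\Big(|F_i(p)|e_i-|F_i|\xi_i+\int(h_{P(p)}-h_P)\xi\Big)_i .
\end{align*}
Both vanish at $p_0$. We claim that both are injective on a small closed coordinate ball $\mathcal W$ about $p_0$.

For $\hat\Psi_1$, suppose that its derivative at $p_0$ annihilates $(\zeta,\dot a)$. The components along $\xi_i$ give $\dot a_i=0$. Then $\dot c_i-\zeta_i=-(\pi\zeta)_i$, so $\V''(\zeta,\zeta')=\sum_i|F_i|\ip{(\pi\zeta)_i}{\zeta_i'}$ by \eqref{eq:H1}. The choice $\zeta'=\pi\zeta\in\ker\V''$ gives $\pi\zeta=0$. Hence $\zeta\in\ker\V''=E$, and $\zeta=0$. For $\hat\Psi_2$, the sum of the components determines $\int h_{P(p)}\xi$. So $\hat\Psi_2(p)$ determines this integral and $S_{P(p)}$, and hence $P(p)$, by Minkowski's uniqueness theorem.

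Let $\mathcal Z$ be the compact set of zeros of $\F_{1,0}$ in $\overline\OO$. For $(h,b)\in\mathcal Z$ put $\Pi(h,b)=(e_i,h(e_i))_i$, where $e_i=z_i/|z_i|$. By Lemma \ref{lem:conc}(2), $\Pi(\mathcal Z)\subset\mathcal W$ if $\eta$ is small and $q$ is large. We claim that, with $\eta$ fixed and $q\to\infty$,
\begin{equation}\label{eq:approx}
\sup_{\mathcal Z}\Big(\|h-h_{P(\Pi)}\|_{C^{1/2}}+|\Psi_1-\hat\Psi_1\circ\Pi|+|\Psi_2-\hat\Psi_2\circ\Pi|\Big)\to0 .
\end{equation}
Take a sequence along which $h$, $b$ and $\Pi$ converge, and let $p=(e_i,a_i)_i$ now denote the limit of $\Pi$. By Lemma \ref{lem:conc}(2), $m_i\,d\xi$ tends to a positive multiple of $\delta_{e_i}$. So the limit body is $P(p)$, and $z_i\to|F_i(p)|e_i$. The function $\ip{b_i}\xi-\log h$ is uniformly Lipschitz. Its limit vanishes at $e_i$, since otherwise the mass of $m_i$ near $e_i$ would tend to $0$ or $\infty$. With \eqref{eq:balance} and \eqref{eq:weak1}, this gives
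\[
b_i\to c_i(p)/a_i+(\log a_i-1)e_i .
\]
Finally, if $\mathcal W$ is small, then $F_i(p)$ contains a disk of fixed radius about $a_ie_i$. So $h_{P(p)}>a_i$ on a punctured cap of fixed radius about $e_i$, and on the rest of $\supp\chi_i$ the same holds because $h_P>1$ there. Hence $\bar e_i(h)\to e_i$. This proves \eqref{eq:approx}, and also the last assertion of the lemma.

On $\mathcal Z\cap\partial\OO$ we have $\|h-h_P\|_{C^{1/2}}=\eta$. So by \eqref{eq:approx}, $\Pi$ maps this set outside a neighborhood of $p_0$ which is independent of $q$. Therefore $\Psi_l$ and $\hat\Psi_l\circ\Pi$ are homotopic through nowhere vanishing maps on $\mathcal Z\cap\partial\OO$, for $l=1,2$. Being continuous and injective, $\hat\Psi_1$ and $\hat\Psi_2$ have degree $\pm1$ at $p_0$. By Hopf's theorem they are homotopic as maps $\mathcal W\setminus\{p_0\}\to(\R^{n+1})^M\setminus\{0\}$, possibly after composing $\hat\Psi_2$ with a reflection. We extend the resulting homotopy from $\Psi_1$ to $\Psi_2$, or to its reflection, from $\mathcal Z\cap\partial\OO$ to $\overline\OO$ by Tietze's theorem. Together with $\F_{1,0}$ it has no zero on $\partial\OO$. A reflection only changes the sign of the degree.
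\end{proof}

\begin{lemma}\label{lem:degree}
The degree of $(\F_{1,0},\Psi_2)$ on $\OO$ is $\pm1$.
\end{lemma}

\begin{proof}
Move $(\sigma,\Lambda)$ along segments from $(1,0)$ to $(1,\Lambda_0)$ and then to $(0,\Lambda_0)$, computing $z_i$ in $\Psi_2$ with the current parameters. At a zero of $(\F_{\sigma,\Lambda},\Psi_2)$ we have $\sum_iz_i=\int\xi S=0$, and hence
\begin{equation}\label{eq:constraints}
\int(h-h_P)\xi=0,\qquad z_i=|F_i|\xi_i .
\end{equation}
By parts (2) and (3) of Lemma \ref{lem:conc}, $S\,d\xi\rightharpoonup S_P$ as $q\to\infty$, uniformly over all zeros in $\overline\OO$ along the path. So $h\to h_P$, and there is no zero on $\partial\OO$.

At $(0,\Lambda_0)$, the function $m_i$ does not depend on $h$. The equation $z_i=|F_i|\xi_i$ says that $b_i$ is a critical point of the strictly convex function
\[
H(b_i)=\frac1q\int\chi_ie^{q(\ip{b_i}\xi-\Lambda_0)}-|F_i|\ip{b_i}{\xi_i}.
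\]
A unit vector $\beta$ satisfies either $\ip\beta{\xi_i}\le-c$, or $\ip\beta\xi\ge c$ on a subset of $D_i$ of measure at least $c$. So $H$ is coercive, uniformly for large $q$. It has a unique critical point $b_i$, and $H(b_i)\le H(\Lambda_0\xi_i)\le C/q-\Lambda_0|F_i|$. Thus $b_i$ is bounded, and any limit $\beta$ of $b_i$ satisfies $\ip\beta{\xi_i}\ge\Lambda_0$ and $\ip\beta\xi\le\Lambda_0$ on $D_i$. Hence $b_i\to\Lambda_0\xi_i$, and consequently $m_i\,d\xi\rightharpoonup|F_i|\delta_{\xi_i}$. The Minkowski problem $\det\rr[h]=\sum_im_i$ now has exactly one solution satisfying \eqref{eq:constraints}, and this solution tends to $h_P$. So there is exactly one zero in $\OO$.

This zero is nondegenerate. Indeed, let $(v,\beta)$ solve the linearized system. Linearizing the derivation of \eqref{eq:constraints} gives $\int v\xi=0$ and $H''(b_i)\beta_i=0$. So $\beta=0$ and $U:\rr[v]=0$. By Hilbert's theorem on the equality case of the infinitesimal Brunn-Minkowski inequality (see \cite{Sch} and \cite[Section 2]{AR}), $v$ is a linear function. Hence $v=0$.
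\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
By Lemmas \ref{lem:exchange} and \ref{lem:degree}, $(\F_{1,0},\Psi_1)$ has degree $\pm1$. By Lemma \ref{lem:local}, all its zeros contribute the same sign. So there is exactly one shrinker with $\|h-h_P\|_{C^{1/2}}<\eta$ and $G(h)=0$. We call it $\Sigma_\alpha^P$. It converges to $\partial P$ by Lemma \ref{lem:exchange}, and Theorem \ref{thm:spectrum} gives its kernel and index.

Now take any sequence of shrinkers with $h\to h_P$ and $q\to\infty$. For $O$ near the identity of $SO(n+1)$, the maps $O\mapsto G(h\circ O^{-1})\in E$ converge uniformly to $O\mapsto\pi(O\xi_1,\dots,O\xi_M)$. The limit is a local diffeomorphism vanishing at the identity. By the Brouwer degree, $G(h\circ O^{-1})=0$ for some $O\to\mathrm{Id}$. So the shrinker is eventually a rotation of $\Sigma_\alpha^P$. This proves the first part.

Next we show that the critical polytopes with $M$ facets form a compact set. For such a polytope, the divergence theorem gives $\sum_i|F_i|\xi_i\otimes\xi_i=|P|\,\mathrm{Id}$ and $\sum_i|F_i|\xi_i=0$. If $Re\in P$ with $|e|=1$, then $(n+1)|P|=\sum_i|F_i|\ge R\sum_i|F_i|\ip{\xi_i}e_+\ge R|P|/2$. So these polytopes are uniformly bounded. Since $\xi_i$ is the centroid of $F_i$, we have $F_i-\xi_i\subset-n(F_i-\xi_i)$. Hence the width of $F_i$ in the direction $\nu_{ij}$ is at most $(n+1)\tan(\theta_{ij}/2)$. If two normals converged to the same vector $\xi_*$ along a sequence, then every facet whose normal tends to $\xi_*$ would have area tending to zero. This is impossible, because the limit has the form \eqref{eq:P} and has a facet with normal $\xi_*$.

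Nondegenerate critical polytopes are isolated up to rotations, and $\iota$ is lower semicontinuous. So, under the hypothesis of the second part, there are finitely many with $M+\iota(P)\le I$ up to rotations. By Theorem \ref{thm:index}, a sequence of shrinkers with $\alpha\to0$ and index at most $I$ subconverges to one of them. The first part completes the proof.
\end{proof}

\section{Classification of ancient solutions}\label{sec:ancient}

In this section $\alpha<\frac1{n+2}$ is fixed, so $q>n+2$. Constants may depend on $\alpha$ and on the flow. Let $\Sigma_t=\partial\Omega_t$ be an ancient flow. Translations in space and time do not affect the limit of \eqref{eq:normalize} as $\tau\to-\infty$. So in the next two propositions we assume that the flow contracts to the origin at $t=0$.

\begin{proposition}\label{prop:estimates}
For $\tau\le0$ we have $c\le\bar u\le C$ and $cg\le\rr[\bar u]\le Cg$, and all derivatives of $\bar u$ are bounded.
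\end{proposition}

\begin{proof}
Let $F=-u_t=K^\alpha$, $f=F/u$, and $d\nu=u\det\rr[u]\,d\xi$. Then $u^{1-q}d\xi=f^qd\nu$, and we have the entropy monotonicity \cite{And97,AGN}
\[
\frac d{dt}\Big(\frac1{q-1}\log\int u^{1-q}+\frac1{n+1}\log|\Omega_t|\Big)=\frac{\int f^{q+1}d\nu}{\int f^qd\nu}-\frac{\int f\,d\nu}{\int d\nu}\ge0 .
\]
Let $t\le-1$, let $\Omega$ be $\Omega_t$ dilated to unit volume, and let $\Omega^\circ$ be its polar body. Then
\[
(q-1)\int_{\Omega^\circ}|y|^{q-n-2}dy=\int h_\Omega^{1-q}\le C .
\]
John's theorem gives $|\Omega^\circ|=|\Omega||\Omega^\circ|\ge c(n)$. If $y_0\in\Omega^\circ$ has maximal norm, then $\frac34y_0+\frac14\Omega^\circ$ is contained in $\Omega^\circ\cap\{|y|\ge|y_0|/2\}$. Since $q>n+2$, we get $|y_0|\le C$. This means $h_\Omega\ge c$, and then $h_\Omega\le C$ because $|\Omega|=1$. Comparison with spheres gives $(\min u)^{1+n\alpha}\le(1+n\alpha)|t|\le(\max u)^{1+n\alpha}$. Hence $c\le\bar u\le C$.

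On an ancient flow, the Harnack inequality \cite{Chow91,And94} gives $\partial_tF(\xi,t)\ge0$. So for any $L>1$
\[
\frac{u(\xi,Lt)-u(\xi,t)}{(L-1)|t|}\le F(\xi,t)\le\frac{u(\xi,t)}{|t|}.
\]
Taking $L$ large, we find $c\le\det\rr[\bar u]\le C$.

By parabolic rescaling it remains to estimate, at $t=-1$, a solution on $[-2,-1]$ for which $u$ and $F$ lie between positive constants. Write $\rr=\rr[u]$ and $R=\tr\rr$. We have $R_t=-\Delta F-nF$ and $\Delta\rr=\nabla^2R+n\rr-Rg$, and $\det^{-\alpha}$ is convex on positive matrices. Therefore
\[
R_t\le\alpha F\,\rr^{-1}:\nabla^2R+\alpha F(n^2-R\tr\rr^{-1}).
\]
Since $\det\rr\le C$, we have $\tr\rr^{-1}\ge cR^{1/(n-1)}$. The maximum principle bounds $R$ on $[-\frac32,-1]$. So the equation is uniformly parabolic and concave, and the Evans-Krylov and Schauder estimates apply.
\end{proof}

\begin{proposition}\label{prop:limit}
As $\tau\to-\infty$, $\bar u$ converges smoothly to a shrinker $h$. If $h$ is nondegenerate, then the convergence is exponential, at a rate depending only on $h$ and $\alpha$.
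\end{proposition}

\begin{proof}
We follow the method of Simon \cite{Sim}, which was applied to the forward limits of these flows by Andrews \cite{And97}. The functional
\[
\mathcal J(u)=\frac1{n+1}\int u\det\rr[u]+\frac1{q-1}\int u^{1-q}
\]
has $L^2$ gradient $\mathcal M(u)=\det\rr[u]-u^{-q}$. By Proposition \ref{prop:estimates}, $\bar u_\tau=a\mathcal M(\bar u)$ for a function $a$ with $c\le a\le C$. Thus $\mathcal J(\bar u)$ is bounded and nondecreasing, and $\bar u(\tau_k)$ converges smoothly to a shrinker $h$ for some $\tau_k\to-\infty$. The function $y(\tau)=\mathcal J(\bar u(\tau))-\mathcal J(h)\ge0$ tends to zero as $\tau\to-\infty$.

For large $k$, the map $\mathcal M:H^{k+2}\to H^k$ is analytic near $h$, and its derivative $J$ is Fredholm of index zero. So the \L ojasiewicz-Simon inequality \cite{Sim,FM} gives $y^\vartheta\le C\|\mathcal M(\bar u)\|_{H^k}$ for some $\vartheta<1$, whenever $\bar u$ is close to $h$ in $H^{k+2}$. By interpolation and Proposition \ref{prop:estimates}, after increasing $\vartheta<1$,
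\begin{equation}\label{eq:LS}
y^\vartheta\le C\|\mathcal M(\bar u)\|_{L^2}
\end{equation}
whenever $\bar u$ is close to $h$ in $L^2$. While this holds, $(y^{1-\vartheta})'\ge c\|\bar u_\tau\|_{L^2}$. Integrating backward from $\tau_k$, we see that $\bar u$ stays within $Cy(\tau_k)^{1-\vartheta}$ of $\bar u(\tau_k)$ for all $\tau\le\tau_k$. Hence $\bar u\to h$.

Suppose that $h$ is nondegenerate. Both sides of \eqref{eq:LS} are invariant under rotations. After a small rotation, $\bar u=h+w$ with $w$ small in $C^2$ and orthogonal to $\ker J$. Then $\|\mathcal M(\bar u)\|_{L^2}\ge c\|w\|_{H^2}$ and $y\le C\|w\|_{H^2}^2$. So \eqref{eq:LS} holds with $\vartheta=\frac12$. It follows that $y'\ge cy$ and $\|\bar u-h\|_{L^2}\le Cy^{1/2}$ for very negative $\tau$, with constants depending only on $h$ and $\alpha$. Interpolation gives exponential decay of all derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ancient}]
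Part (1) is Proposition \ref{prop:limit}. For part (2), fix $\omega>0$ smaller than $|\lambda_I|$ and than the rate in Proposition \ref{prop:limit}. We apply the unstable manifold theorem for fully nonlinear parabolic equations \cite[Section 9.1]{Lun}, which allows zero eigenvalues. It provides a smooth $I$-dimensional manifold in $C^{2,1/2}(\Sn)$, tangent to $\mathrm{span}\{\varphi_1,\dots,\varphi_I\}$ at $h$, with two properties. Its points near $h$ have backward solutions which lie on it and converge to $h$. Conversely, every solution on $(-\infty,0]$ for which $e^{-\omega\tau}(\bar u-h)$ is small in the parabolic H\"older norm lies on it. By Proposition \ref{prop:limit}, every ancient solution converging to $h$ therefore lies on this manifold for very negative $\tau$.

On the manifold, the flow is generated by a smooth vector field with a source at $h$, whose eigenvalues are $-\lambda_1,\dots,-\lambda_I$. By Hartman's theorem \cite{Har}, such a flow is $C^1$ conjugate to its linear part. So there is a $C^1$ chart $\mathcal H$ of the manifold, with $\mathcal H(0)=h$ and $\partial_j\mathcal H(0)=\varphi_j$, such that the solutions converging to $h$ are given for very negative $\tau$ by
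\[
\bar u_{\boldsymbol a}(\tau)=\mathcal H(a_1e^{-\lambda_1\tau},\dots,a_Ie^{-\lambda_I\tau}),\qquad\boldsymbol a\in\R^I .
\]
Each of them extends uniquely forward to an ancient $\alpha$-GCF. Since $\mathcal H$ is $C^1$, \eqref{eq:layer} holds for all $\boldsymbol a,\boldsymbol b\in\R^I$.

It remains to remove the translations, as in \cite{CS1}. We know that $\lambda_1=-1-n\alpha$, with eigenfunction $h$. The infinitesimal Brunn-Minkowski inequality and its equality case say that $\lambda_2=\dots=\lambda_{n+2}=-1<\lambda_{n+3}$, where the eigenfunctions for $-1$ are the linear functions. By \eqref{eq:normalize}, translating the flow by $x_0\in\R^{n+1}$ adds $c_1e^\tau\ip{x_0}\xi$ to $\bar u$, and translating time by $t_0$ adds $e^{(1+n\alpha)\tau}(c_2t_0h+o(1))$, where $c_1,c_2\ne0$. In view of \eqref{eq:layer}, neither changes $a_{n+3},\dots,a_I$. The first shifts $(a_2,\dots,a_{n+2})$ by an arbitrary vector, and the second shifts $a_1$ alone by an arbitrary number. So each class of translates contains exactly one solution with $a_1=\dots=a_{n+2}=0$.
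\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:entropy}]
For a shrinker $\partial\Omega$, the function $z\mapsto\int(h-\ip z\xi)^{1-q}$ is convex. It has a critical point at $z=0$, where its value is $(n+1)|\Omega|$. Hence
\[
\mathcal E_\alpha(\partial\Omega)=-\Big(\frac\alpha{1-\alpha}+\frac1{n+1}\Big)\log\frac{|\Omega|}{|B|}.
\]
Take a sequence of shrinkers with $\alpha\to0$ and entropy at most $\mathcal E_\alpha(\Sigma_\alpha^\triangle)+o(1)$. By Proposition \ref{prop:compact}, it subconverges to the boundary of a body $\Omega\supset B$ with $|\Omega|\ge|\triangle|$, and $S_\Omega$ is a centered isotropic measure on $\partial\Omega\cap\partial B$. So $B$ is the John ellipsoid of $\Omega$. Among such bodies the regular simplex has the largest volume by Ball \cite{Ball}, and it is the only maximizer by Barthe \cite{Bar}. Thus $\Omega$ is a rotation of $\triangle$. By Theorem \ref{thm:unique} and Proposition \ref{prop:examples}, the shrinkers are eventually rotations of $\Sigma_\alpha^\triangle$. This proves the first claim. The second follows from Theorem \ref{thm:ancient}, since $\mathcal E_\alpha(\Sigma_t)$ tends to the entropy of the limit shrinker.
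\end{proof}

\end{document}
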